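\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\k}{\Bbbk}
\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\C{\mathbb{C}}\def\Fp{\mathbb{F}_p}
\def\g{\mathfrak{g}}\def\h{\mathfrak{h}}\def\n{\mathfrak{n}}\def\bb{\mathfrak{b}}
\def\m{\mathfrak{m}}\def\fl{\mathfrak{l}}\def\y{\mathfrak{y}}\def\z{\mathfrak{z}}
\def\cc{\mathfrak{c}}\def\uu{\mathfrak{u}}\def\hg{\widehat{\g}}
\def\K{\mathcal{K}}\def\W{\mathcal{W}}\def\N{\mathcal{N}}\def\Sl{\mathcal{S}}\def\Cat{\mathcal{C}}
\def\sD{\mathsf{D}}\def\sQ{\mathsf{Q}}\def\sF{\mathsf{F}}\def\sk{\mathsf{k}}
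\def\vac{\mathbf{1}}
\DeclareMathOperator\ad{ad}\DeclareMathOperator\Ad{Ad}\DeclareMathOperator\gr{gr}
\DeclareMathOperator\Hom{Hom}\DeclareMathOperator\Res{Res}\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\Op{Op}\DeclareMathOperator\wt{wt}\DeclareMathOperator\ord{ord}
\DeclareMathOperator\pr{pr}\DeclareMathOperator\curv{curv}

\begin{document}

\title{Langlands duality for modular affine Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic $p$, a central character of an affine Lie algebra has two parts, the $p$-character and the Harish-Chandra character. For $p$ larger than the Coxeter number we prove that Langlands duality exchanges them. At a non-critical level, the smooth $\hg$-modules with $p$-character an oper $\chi$ and Harish-Chandra character $\sigma$ form a category equivalent to that of the smooth modules for the affinisation of the dual Lie algebra, at the dual level, with $p$-character $\sigma$ and Harish-Chandra character $\chi$. When the level is not in $\Fp$, every $p$-character is conjugate to an oper. At the critical level we classify the simple smooth modules with a central character and regular $p$-character: they correspond to the opers for the dual group whose $p$-curvature has prescribed invariants. Both results rest on an affine version of Premet's Morita theorem, which holds at every level.
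\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $\k$ of characteristic $p$ and a simple algebraic group $G$ of adjoint type over $\k$, with Lie algebra $\g$ and rank $r$. We assume throughout that $p$ exceeds the Coxeter number $h$. The adjoint group with the dual root system is denoted $\check G$, and objects attached to it carry a check.

A simple $\g$-module has a $p$-character and a Harish-Chandra character, and by Veldkamp's theorem \cite{Ve} these determine the action of the centre of $U(\g)$. Two further results turn this into information about modules. Over the regular $p$-characters $U(\g)$ is an Azumaya algebra, so that each central character belongs to exactly one simple module (see \cite{BG}). Premet's Morita theorem \cite{Pr} expresses a reduced enveloping algebra as a matrix algebra over a reduced finite $W$-algebra. In this paper we prove affine versions of both results. We deduce that for affine Lie algebras the two kinds of character are exchanged by Langlands duality.

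Let $\hg$ be the affine Lie algebra of $\g$ and $V^k(\g)$ its universal vertex algebra at level $k\in\k$. Arakawa and Wang \cite{AW} introduced the $p$-centre of $V^k(\g)$ and the baby Wakimoto modules, and interpreted a character formula of Mathieu \cite{Ma} as the simplicity of one of these modules. Arakawa, Topley and Villarreal \cite{ATV} proved the analogue of Veldkamp's theorem at the critical level $k=-h^\vee$ (for $p\gg0$ in exceptional types). They also found a central element outside the $p$-centre at non-critical levels. Dhillon and Losev \cite{DL} then determined the \emph{Harish-Chandra centre} $V^k(\g)^{G[[t]]}$ at every non-critical level: it is the ring of functions on a space of $\check G$-opers on the Frobenius twisted disc. Our subject is the modules lying over the points of these centres.

Put $\K=\k(\!(t)\!)$. The $p$-character of a smooth $\hg$-module of level $k$ is an element $\chi\in\g(\K)$. Under twisting by $G(\K)$ it transforms as the $\lambda$-connection
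\[
\lambda\partial_t+\chi,\qquad\text{where }\lambda^p=k^p-k .
\]
We fix a Kostant slice $\Sl\subseteq\g$ and call the points of $\Op_G:=\Sl(\K)$ \emph{opers}. We call $\chi$ \emph{regular} if its centraliser in $\g(\K)$ has dimension $r$ over $\K$. Let $\Cat^k(\g)_\chi$ be the abelian category of all smooth modules of level $k$ with $p$-character $\chi$. In Section~\ref{S:W} we construct the principal $W$-algebra $\W^k(\g)$ over $\k$ together with its $p$-centre, whose characters are also indexed by $\Op_G$.

\begin{theorem}\label{T:morita}
Let $k\in\k$.
\begin{enumerate}
\item For $\chi\in\Op_G$, the functor $\Psi$ of Whittaker semi-invariants \eqref{e:Psi} is an equivalence from $\Cat^k(\g)_\chi$ to the category of $\W^k(\g)$-modules with $p$-character $\chi$.
\item If $k\notin\Fp$ then every $p$-character is $G(\K)$-conjugate to an oper. If $k\in\Fp$ then this holds for every regular $p$-character.
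\end{enumerate}
\end{theorem}

Thus for $k\notin\Fp$ the principal $W$-algebra controls every smooth module which has a $p$-character. The characters of the Harish-Chandra centre are indexed by $\Op_{\check G}$; our normalisation is fixed in Sections~\ref{ss:noncrit} and~\ref{ss:crit}. For $\sigma\in\Op_{\check G}$ let $\Cat^k(\g)_\chi^\sigma\subseteq\Cat^k(\g)_\chi$ be the full subcategory of modules with Harish-Chandra character $\sigma$. The following is our main result.

\begin{theorem}\label{T:duality}
Let $k\neq-h^\vee$ and define $\check k$ by $r^\vee(k+h^\vee)(\check k+\check h^\vee)=1$, where $r^\vee$ is the lacing number of $\g$. For all $\chi\in\Op_G$ and $\sigma\in\Op_{\check G}$ there is an equivalence of $\k$-linear abelian categories
\[
\Cat^k(\g)_\chi^\sigma\;\simeq\;\Cat^{\check k}(\check\g)_\sigma^\chi .
\]
Up to equivalence, this category depends only on the gauge classes of $\lambda\partial_t+\chi$ and $\check\lambda\partial_t+\sigma$ under $G(\K)$ and $\check G(\K)$.
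\end{theorem}

At the critical level we determine these categories completely. Let $P_1,\dots,P_r$ be the basic invariants of $\g$ chosen in Section~\ref{ss:slice}. The invariant form identifies $\g/\!/G$ with $\check\g/\!/\check G$, so they can be evaluated on the $p$-curvature $\curv(\sigma)=(\partial_t+\sigma)^p\in\check\g(\K)$.

\begin{theorem}\label{T:critical}
Let $\chi\in\g(\K)$ be regular and $\sigma\in\Op_{\check G}$. The category $\Cat^{-h^\vee}(\g)_\chi^\sigma$ is non-zero if and only if
\begin{equation}\label{e:match}
P_i(-\curv(\sigma))=P_i(\chi)^p\qquad\text{for }i=1,\dots,r.
\end{equation}
In that case it has a unique simple object, and every object is a direct sum of copies of it.
\end{theorem}

\begin{remark}
If $\k$ is uncountable then, by Dixmier's form of Schur's lemma, every simple smooth module has both characters. Theorem~\ref{T:critical} is then a bijection between the simple smooth modules of critical level with a given regular $p$-character and the opers satisfying \eqref{e:match}. For $\mathfrak{sl}_2$ every $\chi\ne0$ is regular. Likewise, for $k\notin\Fp$, Theorem~\ref{T:duality} applies to a twist of every simple smooth module. We do not count the simple objects in Theorem~\ref{T:duality}, and we do not treat non-regular $p$-characters for $k\in\Fp$.
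\end{remark}

The closest result in characteristic zero is Raskin's affine Skryabin theorem \cite{Ra}, which identifies $W$-algebra modules with the Whittaker category of $\hg$-modules and yields a categorical Feigin--Frenkel duality. That category is derived and contains no non-zero ordinary module. In our setting the Whittaker condition is replaced by a condition on the $p$-character. The grading in Section~\ref{S:morita} is modelled on Raskin's subgroups, and the filtration argument on Skryabin's appendix to \cite{Pr}. Semi-invariants are due to Voronov \cite{Vo}. Over $\C$ the existence of oper structures is a theorem of Frenkel and Zhu \cite{FZ}; we give a different argument, based on $p$-curvature. The last assertion of Theorem~\ref{T:duality} is analogous to a conjecture of Frenkel and Gaitsgory \cite{FG} for the critical level over $\C$. A global quantum Langlands correspondence in characteristic $p$ was established, generically and for $\mathrm{GL}_N$, by Travkin \cite{Tr}.

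The paper is arranged as follows. Section~\ref{S:opers} concerns $p$-characters and proves Theorem~\ref{T:morita}(2). In Section~\ref{S:W} we realise $\W^k(\g)$ as a quotient of a ring of invariants in a completion of $V^k(\g)$. This allows it to act on semi-invariants, and Theorem~\ref{T:morita}(1) is proved in Section~\ref{S:morita}. In Section~\ref{S:duality} we reduce Feigin--Frenkel duality modulo $p$, show that it exchanges the two centres, and deduce Theorems~\ref{T:duality} and~\ref{T:critical}.

\section{Connections, opers and $p$-characters}\label{S:opers}

\subsection{The Kostant slice}\label{ss:slice}
Fix a pinning, with subgroups $T,N,B$, Weyl group $W$, decomposition $\g=\n_-\oplus\h\oplus\n$ and $\bb_-=\n_-\oplus\h$. Let $(\cdot|\cdot)$ be the normalised Killing form and $\g=\bigoplus\g_j$ the grading by height. Let $f=\sum f_i\in\g_{-1}$ be the principal nilpotent element and $\psi=(f|\cdot)$. Since $p>h$, the form is non-degenerate, $p\nmid|W|$, and $x^{[p]}=0$ for $x\in\g_j$ with $j\ne0$. We refer to \cite{Ri} for the facts recalled in the next two paragraphs.

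Over $\Z_{(p)}$ the map $\ad f:\g_j\to\g_{j-1}$ is split injective for $j\geq1$ and surjective for $j\le0$. Over this ring choose a graded complement $\y$ to $\g^f$ in $\bb_-$. Then $\g=\n\oplus\y\oplus\g^f$ has a homogeneous basis consisting of the positive root vectors $e_\alpha$, elements $y_\alpha\in\y$ with $\psi([e_\alpha,y_\beta])=\delta_{\alpha\beta}$, and elements $q_i\in\g^f\cap\g_{1-d_i}$. Here $d_1,\dots,d_r$ are the degrees of $W$. Put $\Sl=f+(\n\oplus\y)^\perp$.

Over any field of characteristic $0$ or $p$, the maps $N\times\Sl\to f+\bb$ and $\Sl\to\g/\!/G\cong\h/W$ are isomorphisms. The slice meets precisely the regular geometric orbits, and regular elements have smooth commutative centralisers. Let $P_i$ be the invariant polynomial which restricts to $(\cdot|q_i)$ on $\Sl$. Induction on height gives the Drinfeld--Sokolov normal form: a $\lambda$-connection with matrix in $\sum_i\K^\times f_i+\bb(\K)$ is carried into $\Sl(\K)$ by a unique element of $B(\K)$.

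We shall use that tori over $\K$ have trivial $H^1$, and that reductive groups over $\K$ are quasi-split \cite[\S8.6]{BS}.

\begin{lemma}\label{L:regular}
The Jordan decomposition of any $X\in\g(\K)$ is defined over $\K$. If $X$ is regular then it is $\Ad G(\K)$-conjugate to a point of $\Sl(\K)$.
\end{lemma}
\begin{proof}
Consider the reduced fibre of $\h\to\h/W$ over the $\K$-point given by $X$. As $p\nmid|W|$, the ring of $W$-invariant functions on it is $\K$, so its residue fields are Galois over $\K$. They contain the eigenvalues of $\ad X$, and the first claim follows. If $X$ is regular, its centraliser is the product of the centre of the Levi subgroup $Z_G(X_s)$ and a commutative unipotent group. The former is a torus because $G$ is adjoint. The latter is a vector group via the exponential map, because $p>h$. So the centraliser has trivial $H^1$, and the transporter from $X$ to the point of $\Sl(\K)$ with the same invariants has a $\K$-point.
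\end{proof}

\subsection{Central characters}\label{ss:characters}
In $\hg=\g(\K)\oplus\k K$ we write $x_n=xt^n$, so that $[x_a,x'_b]=[x,x']_{a+b}+a\delta_{a+b,0}(x|x')K$. The restricted structure is $(x_n)^{[p]}=(x^{[p]})_{pn}$ and $K^{[p]}=K$, and we put $\xi(X)=X^p-X^{[p]}$. A module is \emph{smooth} if each vector is killed by $t^n\g[[t]]$ for some $n$. Smooth modules of level $k$ are the same as modules over $V=V^k(\g)$. For us a module over a vertex algebra is a space with fields satisfying the vacuum axiom and the Borcherds identity; no grading is assumed.

We view $\chi\in\g(\K)$ as the functional $X\mapsto\Res(\chi|X)dt$. A smooth module has \emph{$p$-character $\chi$} if each $\xi(x_n)$ acts by $\chi(x_n)^p$. By \cite[\S2.3]{AW},
\begin{equation}\label{e:AW}
Y(\xi(x_{-j-1})\vac,z)=\sum_{n\in\Z}\binom{-n-1}{j}\xi(x_n)z^{-p(n+j+1)},
\end{equation}
and on such a module this field equals $(\partial_z^{(j)}(\chi(z)|x))^p$.

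\begin{lemma}\label{L:ghost}
Let $E$ be a finite dimensional restricted module over a restricted Lie algebra, and let $x^{\rm gh}_n$ be the modes of the normally ordered currents on the fermionic Fock space of $E(\!(t)\!)\oplus E^*(\!(t)\!)$. Then $(x_n^{\rm gh})^p=(x^{[p]})^{\rm gh}_{pn}$.
\end{lemma}
\begin{proof}
The difference commutes with the Clifford algebra, so it is a scalar. For $n\neq0$ it shifts the grading by loop rotation, and for $n=0$ it kills the vacuum.
\end{proof}

An element $g\in G(\K)$ acts on $\hg$ by $X\mapsto\Ad(g)X+\Res(g^{-1}\partial_tg|X)dt\,K$, the unique lift of $\Ad(g)$. This action preserves the restricted structure. Indeed, for $E=\g$ the Fock space is a faithful restricted $\hg$-module of level $2h^\vee$, and $g$ is implemented by an operator on it because it is the unique simple smooth Clifford module. Since $\xi(K)$ acts by $\lambda^p$, twisting gives equivalences
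\begin{equation}\label{e:twist}
\Cat^k(\g)_\chi\simeq\Cat^k(\g)_{g\cdot\chi},\qquad g\cdot\chi=\Ad(g)\chi-\lambda(\partial_tg)g^{-1}.
\end{equation}

A \emph{Harish-Chandra character} is a homomorphism $V^{G[[t]]}\to\k(\!(z)\!)$ which intertwines the translation operators $T^{(n)}$ with $\partial_z^{(n)}$. A module has this character if each $Y(a,z)$, for $a\in V^{G[[t]]}$, acts by the image of $a$. The modes of these fields are $G(\K)$-invariant \cite[\S\S1.3--1.4]{DL}, so \eqref{e:twist} preserves Harish-Chandra characters. We need two further results on invariants. Put $H(\tau)=\prod_i\prod_{n\ge d_i}(1-\tau^n)^{-1}$.

\begin{theorem}\label{T:known}
\begin{enumerate}
\item {\rm\cite[Theorem~1.1]{ATV}} The ring $\k[J_\infty\g]^{G[[t]]}$ of invariant functions on the arc space is generated by the divided derivatives of $P_1,\dots,P_r$.
\item {\rm\cite{DL}} For $k\ne-h^\vee$ the graded algebra $V^{G[[t]]}$ is a polynomial ring with generators of conformal weights $pn$, one for each $i$ and each $n\ge d_i$. Thus its Hilbert series is $H(\tau^p)$.
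\end{enumerate}
\end{theorem}

\subsection{Existence of oper structures}
For $k\in\Fp$ we have $\lambda=0$, and Theorem~\ref{T:morita}(2) is Lemma~\ref{L:regular}. The remaining case is the following.

\begin{proposition}\label{P:oper}
If $\lambda\ne0$ then every $\lambda$-connection is gauge equivalent to an oper.
\end{proposition}

The proof is an induction over twisted Levi subgroups, so we enlarge the setting. Let $\partial$ be an $\Fp^\times$-multiple of $t\partial_t$, so that $\partial^p=\partial$. Let $\m$ be the Lie algebra of an adjoint semisimple $\K$-group whose simple factors have Coxeter numbers less than $p$. Assume that the group splits over a tame extension $F=\k(\!(u)\!)$, where $u^n=t$ and $p\nmid n$, and let $\Gamma$ be the Galois group.

A \emph{connection} is a derivation $\nabla$ of the Lie ring $\m$ satisfying the Leibniz rule for $\partial$. A \emph{frame} is an isomorphism $\m\otimes F\cong\bar\m(\!(u)\!)$ with $\bar\m$ a pinned Lie algebra over $\k$. The Killing form is non-degenerate, so in a frame $\nabla=\partial+\ad A$. The $p$-curvature is the horizontal element $\Theta\in\m$ with $\ad\Theta=\nabla^p-\nabla$. We say that $A$, or $\nabla$, is \emph{transversal} to the standard Borel subalgebra if $A$ has no components of height less than $-1$ and all its negative simple root components are non-zero. By conjugation this makes sense for any Borel subalgebra. An \emph{oper structure} is a $\Gamma$-stable Borel subalgebra of $\m\otimes F$ transversal to $\nabla$. After multiplying a $\lambda$-connection by $t/\lambda$, our task is to show that every connection on $\g(\K)$ has an oper structure.

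\begin{lemma}\label{L:hensel}
Suppose that in some frame $\Gamma$ acts by rotations of $u$ composed with automorphisms of $\bar\m$, and that $u^sA\in A_0+u\bar\m[[u]]$ with $s\ge0$. If $A_0\in\bar\m$ is transversal to a $\Gamma$-stable Borel subalgebra of $\bar\m$, then $\nabla$ has an oper structure.
\end{lemma}
\begin{proof}
Take the Borel subalgebra to be standard. For $l\geq1$, a gauge transformation congruent to $1+u^lx$ modulo $u^{l+1}$ fixes the coefficients of $u^sA$ below $u^l$. It changes the coefficient of $u^l$ by $[x,A_0]-cx$, for a scalar $c$. The resulting map $\bar\m\to\bar\m/\bar\m_{\ge-1}$ is onto, because its component of height $-1$ maps $\bar\m_j$ onto $\bar\m_{j-1}$ for $j\le0$. So the coefficients can be moved into $\bar\m_{\ge-1}$ one at a time. As $p\nmid|\Gamma|$, at each step we can choose $u^lx$, and then the gauge transformation, to be $\Gamma$-invariant.
\end{proof}

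\begin{lemma}\label{L:toral}
If $\nabla$ preserves the Lie algebra of a tamely split maximal $\K$-torus, then it has an oper structure.
\end{lemma}
\begin{proof}
We use induction on $\dim\m$. Let $F$ split the torus, and let $X_*$ be its cocharacter lattice. In a frame adapted to the torus we have $A=a\in X_*\otimes F$ and
\begin{equation}\label{e:toralcurv}
\Theta=a^{[p]}+\partial^{p-1}a-a .
\end{equation}

\emph{Case 1: $a$ has no pole.} Then $\Theta\in X_*\otimes\k[[u^p]]$. Choose an additive complement $\k'$ to $\Fp$ in $\k$. There is a unique $b\in X_*\otimes(\k'\oplus u^p\k[[u^p]])$ with $b^{[p]}-b=\Theta$, and it is $\Gamma$-invariant and horizontal. The connection $\nabla-\ad b$ has zero $p$-curvature. By Cartier descent its kernel $\m'$ is a form of $\m$ over $\K^p$, and $b$ lies in a Cartan subalgebra of $\m'$ which splits over $F^p$. The roots take integral values on $b$, so $b$ lies in a parahoric subalgebra of $\m'$, and hence in an Iwahori subalgebra.

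The group of $\m'$ is a product of Weil restrictions of quasi-split absolutely simple groups. Treating each factor over its own field of definition, we may assume that it is absolutely simple. Take $F$ to be its minimal splitting field. Then $\m'=\bar\m(\!(u^p)\!)^\Gamma$, where a generator of $\Gamma$ acts on $\bar\m$ by a pinned automorphism $\vartheta$ of order $n\le3$. Iwahori subalgebras are conjugate \cite{Ti}, so we may assume
\[
\nabla=\partial+\ad b,\qquad b\in\bar\m_{\geq0}+u^p\bar\m[[u^p]].
\]
The roots take values in $\k'$ on the diagonal part of the constant term of $b$.

Let $m$ be the linear function on roots with $m(\alpha_i)=n$ if $\vartheta\alpha_i=\alpha_i$ and $m(\alpha_i)=1$ otherwise. There is a $\Gamma$-invariant $F$-point $g$ of the standard torus with $\alpha(g)\in\k^\times u^{m(\alpha)}$ for all $\alpha$. If $n=1$ or the type is ${\sf A}_{2l}$, then $m$ is the height, so $0<m(\alpha)<p$ for $\alpha>0$. Consider the remaining cases. If $\alpha>0$ is fixed by $\vartheta$, then $m(\alpha)/n$ is an integer between $1$ and the height of $\alpha$, and the $-\alpha$ component of $b$ lies in $u^{np}\k[[u^{np}]]$. On the other positive roots the maximum of $m$ is $2l-1$, $2l-3$, $11$, $5$ in types ${}^2{\sf A}_{2l-1}$, ${}^2{\sf D}_l$, ${}^2{\sf E}_6$, ${}^3{\sf D}_4$ respectively. In each type this is one less than the Coxeter number.

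Hence in all cases $p\nmid m(\alpha)$, and after the gauge transformation $g$ all root components of $A$ lie in $u\k[[u]]$. The constant term $A_0$ is diagonal and $\vartheta$-fixed, with root values in $\k'+\Fp^\times$, so it is regular semisimple. It is conjugate to $A_0+f$ by a unique element of the negative unipotent subgroup, and this element is therefore $\vartheta$-fixed. Now apply Lemma~\ref{L:hensel} with $s=0$.

\emph{Case 2: $a=u^{-s}a_0+\cdots$ with $s>0$ and $a_0\ne0$.} The roots vanishing on $a_0$ are those for which $\nabla$ has a pole of order less than $s$ on the root line. So they define a proper reductive $\K$-subgroup $L$, which becomes a Levi subgroup over $F$. Its centre $Z$ is a torus, and $\nabla$ preserves both summands of $\fl=\Lie Z\oplus[\fl,\fl]$. By induction $[\fl,\fl]$ has an oper structure.

Choose a Kostant slice $\Sl_L=f_L+\sum\k b_i$ for the split form of $[\fl,\fl]$, with $b_i$ homogeneous of height $\delta_i-1$. By averaging we may assume that it is stable under the diagram automorphisms induced by $\Gamma$. Since $L(F)\to L_{\rm ad}(F)$ is onto, a change of frame by $L(F)$ puts the oper in normal form:
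\[
A=z+u^{-s}\Big(f_L+\sum c_ib_i\Big),\qquad c_i\in F,\qquad z=u^{-s}a_0+\cdots\in\Lie Z\otimes F.
\]
We claim that all $c_i$ lie in $u\k[[u]]$. Otherwise $\epsilon=\max_i(-\operatorname{val}(c_i)/\delta_i)\ge0$. Over a tame extension, the gauge transformation $\check\rho_L(u^\epsilon)$ gives the connection on $[\fl,\fl]$ a leading term $u^{-s-\epsilon}Y$ with $Y\in\Sl_L\setminus\{f_L\}$. As $Y$ is not nilpotent, $\ad\Theta$ has an eigenvalue on $\fl$ with a pole of order $p(s+\epsilon)$. This contradicts \eqref{e:toralcurv}. Thus $u^sA$ is integral, and its constant term $A_0=a_0+f_L$ is regular.

In the present frame each $\gamma\in\Gamma$ acts as a rotation of $u$ followed by an $F$-linear automorphism normalising $L$. By uniqueness of the normal form this automorphism is constant on $[\fl,\fl]$. So it has the form $z_\gamma c_\gamma$, where $z_\gamma\in Z(F)$ and $c_\gamma$ is constant. The invariance of $\nabla$ shows that $c_\gamma$ rescales $A_0$.

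By Section~\ref{ss:slice}, the set $\mathcal T$ of Borel subalgebras of $\bar\m$ transversal to $A_0$ is a torsor under the centraliser $Z(\k)\times Z_u(\k)$ of $A_0$, where $Z_u$ is commutative and unipotent. The same holds over $F$. Therefore $Z(F)\mathcal T$ is a $\Gamma$-stable torsor under $Z(F)\times Z_u(\k)$. We have $H^1(\Gamma,Z(F))=0$ since $Z$ is a torus, and $H^1(\Gamma,Z_u(\k))=0$ since $p\nmid|\Gamma|$. So this torsor has a fixed point. After a change of frame by $Z(F)$, which does not alter $A_0$, the fixed point lies in $\mathcal T$. Freeness of the action then forces every $z_\gamma$ to be constant, and Lemma~\ref{L:hensel} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:oper}]
For $s\gg0$ the gauge transformation $\check\rho(t^s)$ takes a connection matrix in $f+\bb(\K)$ into $t^{-s}(f+t\g[[t]])$. So by Lemma~\ref{L:hensel} the connections on $\g(\K)$ admitting an oper structure form a $t$-adically open set.

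Given $\nabla$, choose a minimal $\nabla$-stable parabolic subalgebra over $\K$. We may assume that it is standard, with Levi factor $\fl$. Evaluating a suitable cocharacter at $t^{ps}$ and letting $s\to\infty$, we see that the projection of $A$ to $\fl$ is a limit of gauge transforms of $A$. So we may assume that $A\in\fl$ and that no proper parabolic $\K$-subalgebra of $\fl$ is $\nabla$-stable.

The Jordan components of $\Theta$ are rational by Lemma~\ref{L:regular}. The generalised kernel of $\ad\Theta$ is $\nabla$-stable. So are its centre and its derived algebra, which are complementary and contain $\Theta_s$ and $\Theta_n$ respectively. Hence $\Theta_n$ is horizontal. Over a separable closure we can make $\Theta_n$ constant by a gauge transformation in the Levi subgroup, and then $A$ centralises it. So $\nabla$ preserves the canonical parabolic subalgebra of $\fl$ attached to $\Theta_n$ \cite[\S5.9]{Ja}, which is defined over $\K$. It follows that $\Theta_n=0$.

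Now $\nabla^p=\nabla$ on the centraliser of $\Theta$, so the horizontal elements give a $\K^p$-form of this centraliser. One of them is therefore regular semisimple in $\g(\K)$. Its centraliser is a $\nabla$-stable Cartan subalgebra, which is tamely split as $p\nmid|W|$. Lemma~\ref{L:toral} completes the proof.
\end{proof}

\section{Modular $W$-algebras}\label{S:W}

\subsection{The completed BRST complex}\label{ss:brst}
Let $R=\Z_{(p)}[\sk]$, mapping to $\k$ by $\sk\mapsto k$. The constructions in this subsection are made over $R$ or over $\k$; a subscript $R$ indicates the former. Put $\tilde x_n=x_n-\psi(x)\delta_{n,-1}$, so that
\begin{equation}\label{e:comm}
[\tilde x_a,\tilde x'_b]=\psi([x,x'])\delta_{a+b,-1}+\widetilde{[x,x']}_{a+b}+ak(x|x')\delta_{a+b,0}.
\end{equation}
Let $\Lambda$ be the fermionic vertex algebra with fields $\sum\varphi_{\alpha,n}z^{-n-1}$ and $\sum\varphi^\alpha_nz^{-n-1}$ for $\alpha>0$, where $[\varphi_{\alpha,a},\varphi^\beta_b]=\delta_{\alpha\beta}\delta_{a+b,-1}$. Put $C=V\otimes\Lambda$. Define the \emph{weight} and \emph{order} of a mode by
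\[
\wt\tilde x_n=-n-j,\qquad\ord\tilde x_n=1-2j\qquad(x\in\g_j).
\]
Give $\varphi_{\alpha,n}$ the weight and order of $\tilde e_{\alpha,n}$, and $\varphi^\alpha_n$ those of $y_{\alpha,n}$.

Weight is a grading on $C$. When they are non-zero, the three terms on the right of \eqref{e:comm} have order lower than that of the left side by $0$, $1$ and $2$. So order defines an ascending filtration $F_sC$, spanned by PBW monomials, and $(F_sC)_{(n)}F_{s'}C\subseteq F_{s+s'}C$. The \emph{symbol} of an element is its leading term for this filtration. The space $\gr C$ is the free supercommutative algebra on the negative modes. For $n\ge0$, the mode $e_{\alpha,n}$ acts on it as $\partial/\partial y_{\alpha,-1-n}$ and $q_{i,n}$ acts as zero.

A mode with index $n$ has $2\wt-\ord=-2n-1$. Hence PBW monomials of weight $\Delta$ have order at most $2\Delta$, and only finitely many have a given order. Let $\widehat V\subseteq\widehat C$ be obtained by completing each weight space for the filtration. An element of weight $\Delta$ is now an arbitrary formal combination of PBW monomials of that weight. All products $a_{(n)}b$ extend by continuity.

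The BRST differential is $d=Q_{(0)}$, where
\[
Q=\sum_\alpha\tilde e_{\alpha,-1}\varphi^\alpha_{-1}\vac-\frac12\sum_{\alpha,\beta,\gamma}c_{\alpha\beta}^\gamma\varphi^\alpha_{-1}\varphi^\beta_{-1}\varphi_{\gamma,-1}\vac
\]
and $c_{\alpha\beta}^\gamma$ are the structure constants of $\n$. It preserves weight and the filtration. The modes $\varphi^\alpha_n$ and $\varphi_{\alpha,n}$ have cohomological degrees $1$ and $-1$. Put $\hat x_n=\tilde x_n+x_n^{\rm gh}$, using the actions of $\n$ on $\n$ and of $\bb_-$ on $\g/\bb_-\cong\n$. The following facts are standard \cite{dBT}, \cite[\S15.2]{FB}. They are expressed by identities with coefficients in $R$, so they hold over $R$ and $\k$.
\begin{enumerate}
\item[(a)] We have $[d,\varphi_{\alpha,n}]=\hat e_{\alpha,n}$, and the modes $\varphi_{\alpha,n},\hat e_{\alpha,n}$ with $n<0$ span a Lie superalgebra $\cc$.
\item[(b)] The fields $\varphi^\alpha(z)$ and $\hat x(z)$, for $x\in\bb_-$, freely generate a $d$-stable vertex subalgebra $C_-$. Its part $C_-^0$ of degree zero is the affine vertex algebra of $\bb_-$ for the form $(k+h^\vee)(\cdot|\cdot)$.
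\item[(c)] The action map $U(\cc)\otimes C_-\to C$ is an isomorphism of complexes.
\end{enumerate}
The operators $\hat x_n$ and $\tilde x_n$ have the same symbol, so (c) is a filtered isomorphism. The weight spaces of $C_-$ have finite rank, and $F_{-1}C_-=0$. Thus the projection along $\cc C$ extends to a filtered chain map $\pr:\widehat C\to C_-$.

\begin{lemma}\label{L:pr}
Every cocycle $a\in\widehat C$ is cohomologous to $\pr a$. On cocycles of degree zero, $\pr$ preserves all products $a_{(n)}b$.
\end{lemma}
\begin{proof}
The associated graded complex of $\ker\pr$ is the tensor product of $\gr C_-$ with the augmentation ideal of the Koszul complex $S(\cc)$, so it is acyclic. By completeness $\ker\pr$ is acyclic, which is the first claim. It follows that $a_{(n)}b-(\pr a)_{(n)}\pr b$ is a coboundary. Since $C_-^{-1}=0$, coboundaries of degree zero are killed by $\pr$.
\end{proof}

\subsection{Invariants and the $W$-algebra}
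For $n\ge0$ the root subgroup of $G[[t]]$ attached to $e_{\alpha,n}$ acts on $V$ through the divided powers $e_{\alpha,n}^{(j)}$, which are defined over $R$. Over $\Q[\sk]$, and hence over $R$ and $\k$, the operator $e^{(j)}_{\alpha,n}$ has order $j\ord e_{\alpha,n}$ and induces the $j$th divided derivative in $y_{\alpha,-1-n}$ on $\gr V$. Let $\N\subseteq\widehat V$ be the common kernel of these operators for $j\ge1$. Fix an ordering for PBW monomials, and let $\varepsilon$ delete the monomials which involve some $y_{\alpha,n}$.

\begin{lemma}\label{L:inv}
Over $R$ and over $\k$, the map $\varepsilon$ is a bijection from $\N$ to $\varepsilon(\widehat V)$, and it preserves symbols. The space $\N$ over $\k$ is the closed span of the image of $\N_R$.
\end{lemma}
\begin{proof}
The symbol of an element of $\N$ is killed by all divided derivatives in the variables $y$, so it does not involve them. Hence $\varepsilon$ is injective on $\N$ and preserves symbols.

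For surjectivity we first work over $\Q[\sk]$. Suppose that $a$ is homogeneous in weight and that $e_{\alpha,n}a$ has order at most $s+\ord e_{\alpha,n}$, for all $\alpha$ and $n\ge0$. Then $[e_{\alpha,n},e_{\beta,l}]a$ has order less than $s+\ord e_{\alpha,n}+\ord e_{\beta,l}$. So the classes of the $e_{\alpha,n}a$ in $\gr V$ are the coefficients of a closed polynomial one-form in the variables $y$. By the Poincar\'e lemma there is $b$ of order $s$, with $\varepsilon(b)=0$, such that $a-b$ satisfies the same condition with $s-1$ in place of $s$. Starting from $a_0\in\varepsilon(\widehat V_R)$ and iterating, we obtain an invariant $a$ with $\varepsilon(a)=a_0$.

Suppose that some coefficient of $a$ is not in $R$, and let $s$ be the largest order of a monomial where this happens. Write $a=a'+b$, where $a'\in V_R$ collects the monomials of order greater than $s$. For each non-trivial product $u$ of divided powers, $ub=-ua'$ is integral. So every non-trivial divided derivative of the symbol of $b$ is integral. Since $\varepsilon(b)$ is integral too, the symbol of $b$ is integral, a contradiction.

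Finally, reduce to $\k$ the invariants attached to single monomials $a_0$. Arbitrary linear combinations of those of a given weight converge, and the claims over $\k$ follow.
\end{proof}

The space $\N_R$ is the commutant of the fields $e_\alpha(z)$. So $\N_R$, and hence $\N$, is closed under all products and consists of cocycles. Let $w_i$ be the image under $\pr$ of the invariant $a$ with $\varepsilon(a)=q_{i,-1}\vac$. It has weight $d_i$ and symbol $q_{i,-1}$. Write $w_{i,n}=(w_i)_{(n)}$.

Put $\W_R=\ker(d:C^0_{-,R}\to C^1_{-,R})$. On $\gr C^0_{-,R}=R[y_{\alpha,n},q_{i,n}\mid n<0]$ the differential is the de Rham differential in the variables $y$, so $\gr\W_R\subseteq R[q_{i,n}\mid n<0]$. It follows that the ordered monomials in the $w_{i,n}$ with $n<0$, applied to $\vac$, form a basis of $\W_R$ compatible with the filtration. In particular $\W_R=\pr\N_R$, and it is a direct summand of $C^0_{-,R}$.

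\begin{definition}
The \emph{principal $W$-algebra} over $\k$ is $\W=\W^k(\g):=\W_R\otimes_R\k\subseteq C_-^0$.
\end{definition}

By Lemmas~\ref{L:pr} and~\ref{L:inv}, $\pr:\N\to\W$ is surjective and preserves all products. The complex specialisations of $\W_R$ are the usual $W$-algebras. As for modular finite $W$-algebras \cite{GT}, it matters that $\N$ is defined using the group and not just its Lie algebra.

\subsection{The $p$-centre of the $W$-algebra}\label{ss:pcentre}
Let $S=S(\hg/\g[[t]])/(K-\lambda)$ be the ring of functions on $\lambda$-connections on the disc. It is a polynomial ring in the $\tilde x_n$ with $n<0$, and $\n[t]$ acts on it by derivations according to \eqref{e:comm}, with $\lambda$ in place of $k$. The proof of Lemma~\ref{L:inv} applies to $S$ without change, using the specialisation $\sk\mapsto\lambda$. Let $v_i\in\widehat S$ be the invariant with $\varepsilon(v_i)=q_{i,-1}$. Its restriction to $f+\bb[[t]]$ is the $N[[t]]$-invariant function which equals $q_{i,-1}$ on $\Sl[[t]]$.

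By Section~\ref{ss:characters}, $\xi$ induces a $p$-semilinear $G[[t]]$-equivariant ring isomorphism from $S$ to the $p$-centre of $V$. It sends $\tilde x_n$ to $(\tilde x_n^p-(x^{[p]})_{pn})\vac$, whose symbol is $\tilde x_n^p$. So it multiplies weights and orders by $p$ and extends to completions, and $\xi(v_i)\in\N$. Define
\[
\zeta_i=\pr\xi(v_i)\in\W .
\]
This element is central, with weight $pd_i$ and symbol $q_{i,-1}^p$. By \eqref{e:AW} we have $T^{(n)}\zeta_i=0$ for $p\nmid n$, while $T^{(pn)}\zeta_i$ has symbol $q_{i,-1-n}^p$. Hence the $T^{(pn)}\zeta_i$ freely generate a central subalgebra $\z_p\W$, the \emph{$p$-centre}, with Hilbert series $H(\tau^p)$. Its characters correspond to $r$-tuples of elements of $\k(\!(z^p)\!)$, and so to opers. We say that a $\W$-module has \emph{$p$-character} $\chi\in\Op_G$ if
\begin{equation}\label{e:Wpchar}
Y(\zeta_i,z)=(\chi(z)|q_i)^p\qquad\text{for }i=1,\dots,r.
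\end{equation}

\section{Semi-invariants and the Morita theorem}\label{S:morita}

\subsection{A degeneration of the reduced enveloping algebra}
Fix $\chi\in\Op_G$. Let $U$ be the quotient of $U(\g[t^{\pm1}]\oplus\k K)$ by the relations $K=k$ and $\xi(x_n)=\chi(x_n)^p$. We refer to $\tilde e_{\alpha,n}$, $y_{\alpha,n}$ and $q_{i,n}$ as its \emph{generators}. They satisfy \eqref{e:comm} and
\begin{equation}\label{e:ppower}
\tilde x_n^p=(x^{[p]})_{pn}+(\chi-f)(x_n)^p .
\end{equation}
The first term vanishes unless $x\in\h$, and the second vanishes unless $x$ is one of the $q_i$. Define the \emph{degree} of a mode by
\[
\deg=m\ord+2\wt .
\]
Here $m$ is a positive odd integer, so large that $\deg q_{i,n}>0$ whenever $\chi(q_{i,n})\neq0$. Such an $m$ exists because $\ord q_{i,n}>0$ and $\chi(q_{i,n})=0$ for $n\gg0$. Each generator has odd degree, and we call it positive or negative accordingly. There are finitely many generators of each degree.

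In this section monomials are \emph{ordered} by decreasing degree, and are \emph{restricted} if all exponents are less than $p$. The restricted ordered monomials form a basis of $U$. The right side of \eqref{e:ppower} and the last two terms of \eqref{e:comm} have lower degree than the corresponding left sides. So the basis monomials of degree at most $s$ span the terms $U_{\le s}$ of an algebra filtration, and
\[
\gr U=\sD\otimes\sQ,\qquad\sQ=\k[q_{i,n}\mid n\in\Z]/(q_{i,n}^p).
\]
Here $\sD$ is the tensor product of the restricted Weyl algebras generated by the pairs $\tilde e_{\alpha,n},y_{\alpha,-1-n}$. Each factor is a $p\times p$ matrix algebra, and the members of a pair have opposite degrees.

A \emph{good filtration} on a $U$-module $M$ is an exhaustive ascending filtration, compatible with that of $U$, such that $M_{\le s}=0$ for $s\ll0$. A module with a good filtration is smooth. Let $\sF$ be the Fock module of $\sD$, generated by a vector of degree zero killed by the negative generators. For a good filtration we have
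\begin{equation}\label{e:SvN}
\gr M=\sF\otimes\overline M,
\end{equation}
where $\overline M\subseteq\gr M$ is the graded $\sQ$-module of vectors killed by the negative generators of $\sD$. Indeed, a homogeneous vector is killed by all but finitely many of these generators, so \eqref{e:SvN} reduces to the corresponding fact for a matrix algebra.

\begin{lemma}\label{L:canonical}
Every $M\in\Cat^k(\g)_\chi$ has a good filtration given by $M_{\le s}=\{v\mid U_{<-s}v=0\}$. For this filtration $M_{<0}=0$, and a non-zero homogeneous vector of $\gr M$ killed by all negative generators has degree $0$.
\end{lemma}
\begin{proof}
Compatibility with $U$ and the vanishing of $M_{<0}$ are clear. A given $v$ is killed by all generators below some degree. So the restricted ordered monomials which do not kill $v$ involve only finitely many negative generators, and their degrees are bounded below. Thus the filtration is exhaustive.

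Suppose that $v\in M_{\le s}$ with $s>0$, and that $uv\in M_{<s+\deg u}$ for every negative generator $u$. An ordered monomial of degree at most $-s$ has the form $u'u$ with $u$ a negative generator and $\deg u'\le-s-\deg u$. It therefore kills $v$, and so $v\in M_{<s}$.
\end{proof}

For $s\ge0$ put $X_s=U/UU_{<-s}$. Its quotient filtration vanishes below degree $-s$, so it is good. By \eqref{e:comm} and \eqref{e:ppower}, the span of the negative generators is closed under commutators and $p$th powers. Hence $UU_{<-s}$ is spanned by the restricted ordered monomials whose negative factors have total degree less than $-s$. This gives
\begin{equation}\label{e:grX}
\gr X_s=\gr U/(\gr U)(\gr U)_{<-s}.
\end{equation}

\subsection{Semi-invariants}
Let $\uu_+$ and $\uu_-$ be the spans of the $\tilde e_{\alpha,n}$ with $n\ge0$ and $n<0$ respectively. They generate restricted enveloping algebras $u(\uu_\pm)\subseteq U$. For $M\in\Cat^k(\g)_\chi$ define
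\begin{equation}\label{e:Psi}
\Psi(M)=M^{\uu_+}/(M^{\uu_+}\cap\uu_-M).
\end{equation}

\begin{lemma}\label{L:action}
The modes of elements of $\N$ act on $M$ and on $\Psi(M)$. The latter action factors through $\pr$, and makes $\Psi(M)$ a $\W$-module with $p$-character $\chi$.
\end{lemma}
\begin{proof}
Give $M$ a good filtration. Degree is a grading on $\Lambda$, and it is bounded below because almost all of the fermionic creation operators are positive. So the filtration on the $C$-module $M\otimes\Lambda$ is bounded below. If $a\in F_sC$ has weight $\Delta$, the formula for normally ordered products shows that $a_{(n)}$ has degree at most
\begin{equation}\label{e:estimate}
ms+2(\Delta-n-1).
\end{equation}
Hence the action of modes extends to $\widehat C$, and only finitely many monomials contribute on any vector. We can always take $s=2\Delta$. So \eqref{e:estimate} shows that $Y(a,z)$ is a field. It also bounds the number of non-zero terms in a Borcherds identity for $a,b$, applied to a given vector, in terms of the weights of $a$ and $b$. The Borcherds identity therefore holds for $\widehat C$ by continuity.

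By the commutator formula the modes of $a\in\N$ commute with $\uu_+$ and $\uu_-$, so they act on $\Psi(M)$. Suppose that $\pr a=0$. Then $a=db$ by Lemma~\ref{L:pr}. If $v\in M^{\uu_+}$ then $d(v\otimes\vac)=0$, and so
\[
a_{(n)}v\otimes\vac=d\big(b_{(n)}(v\otimes\vac)\big).
\]
The component of any coboundary along $M\otimes\vac$ lies in $\uu_-M$. Indeed, apart from the terms $\tilde e_{\alpha,l}\varphi^\alpha_{-1-l}$ with $l<0$, every term of $d$ contains a fermionic creation operator which can be moved to the left. Thus $a_{(n)}v\in\uu_-M$, and the action factors through $\W$.

Finally, $v_i-q_{i,-1}$ is a series of monomials involving the variables $y$, and $(\chi|\y)=0$. By \eqref{e:AW}, $Y(\xi(v_i),z)$ acts on $M$ by $(\chi(z)|q_i)^p$.
\end{proof}

\begin{proposition}\label{P:gr}
Let $M$ have a good filtration. After shifting the induced filtration on $\Psi(M)$ by a constant independent of $M$, there is an isomorphism $\gr\Psi(M)\cong\overline M$, natural for filtered maps. The operator $w_{i,n}$ has degree at most $\deg q_{i,n}$ and induces $q_{i,n}$ on $\overline M$.
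\end{proposition}
\begin{proof}
Write $\sF=\sF_+\otimes\sF_-$, where $\sF_\pm$ comes from the pairs with $\tilde e_{\alpha,n}\in\uu_\pm$. All generators in $\uu_+$ are negative, so $\sF_+$ is the graded dual of the regular module of $\gr u(\uu_+)$. Almost all generators in $\uu_-$ are positive, so $\sF_-$ is free of rank one over $\gr u(\uu_-)$. Put $I=(\gr M)^{\uu_+}=\sF_-\otimes\overline M$.

Choose a filtered linear map $\varpi:M\to I$ inducing the projection $\sF_+\otimes I\to I$. Let $M'\subseteq\Hom_\k(u(\uu_+),I)$ be the space of maps which raise the filtration by a bounded amount, filtered by this amount. The $\uu_+$-module map $M\to M'$ sending $v$ to $u\mapsto\varpi(uv)$ is an isomorphism on associated graded spaces. Both filtrations are exhaustive and bounded below, so it is a filtered isomorphism. Taking invariants gives $\gr(M^{\uu_+})=I$.

Next lift a homogeneous basis of $\gr M$ over $\gr u(\uu_-)$. Applying the restricted ordered monomials in $\uu_-$ to the lifts, we obtain a basis of $M$ compatible with the filtration. The basis vectors with a non-empty monomial span $\uu_-M$. Hence $\gr(\uu_-M)=\uu_-\gr M$, and
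\[
\gr(M^{\uu_+}\cap\uu_-M)\subseteq I\cap\uu_-\gr M=\uu_-I .
\]
For the reverse inclusion take $a\in\N$ with $\varepsilon(a)=\tilde e_{\alpha,-1}\vac$. It has negative order, so $\pr a=0$. By Lemma~\ref{L:action}, $a_{(n)}$ maps $M^{\uu_+}$ into $M^{\uu_+}\cap\uu_-M$. By \eqref{e:estimate} it induces $\tilde e_{\alpha,n}$ on $I$.

Therefore $\gr\Psi(M)=I/\uu_-I=(\sF_-/\uu_-\sF_-)\otimes\overline M$, and the first factor is one dimensional. The statement about $w_{i,n}$ also follows from \eqref{e:estimate}.
\end{proof}

\subsection{A spanning set for $\W$-modules}
Give $w_{i,n}$ the weight, order and degree of $q_{i,n}$. Let $\mathcal B_s$ be the set of restricted ordered monomials in the $w_{i,n}$ whose negative factors have total degree at least $-s$.

\begin{lemma}\label{L:span}
Let $v$ be a vector in a $\W$-module with $p$-character $\chi$. There is $s\ge0$ such that every product of modes $w_{i,n}$ of degree less than $-s$ kills $v$. For any such $s$, the submodule generated by $v$ is spanned by $\mathcal B_sv$.
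\end{lemma}
\begin{proof}
For $l\geq0$ the mode $q_{i,l}$ acts as zero on $\gr C$, so $w_{i,l}w_j$ has order less than $\ord w_i+\ord w_j$. Expand it in the monomial basis of $\W$. The commutator formula then expresses $[w_{i,a},w_{j,b}]$ as a sum of products of modes of the same weight as $w_{i,a}w_{j,b}$ and of lower order. The sum is finite on each vector.

Similarly $\zeta_i-w_{i,-1}^p\vac$ has order less than $p\ord w_i$. Let $w_\pm(z)$ be the regular and polar parts of $Y(w_i,z)$. Then
\[
Y(w_{i,-1}^p\vac,z)=\sum_j\binom pj w_+(z)^jw_-(z)^{p-j}=w_+(z)^p+w_-(z)^p .
\]
Take the coefficient of $z^{-p(n+1)}$ in \eqref{e:Wpchar} and reorder. We find that $w_{i,n}^p-\chi(q_{i,n})^p$ is a locally finite sum of products of the same weight as $w_{i,n}^p$ and of lower order. If $\chi(q_{i,n})\ne0$ then $w_{i,n}^p$ has positive degree.

Both kinds of relation therefore lower the order and the degree. The order of a product of modes is a non-negative integer. By induction on it, a product of degree $D$ applied to $v$ is a finite combination of restricted ordered monomials of degree at most $D$ applied to $v$. The first claim now follows as in Lemma~\ref{L:canonical}. The second holds because the restricted ordered monomials outside $\mathcal B_s$ kill $v$.
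\end{proof}

\subsection{Proof of Theorem~\ref{T:morita}(1)}
\emph{Step 1: $\Psi$ is exact and faithful.} Given a short exact sequence, choose a good filtration on the middle term and give the other terms the induced filtrations. The sequence of associated graded modules is exact. By \eqref{e:SvN} and Proposition~\ref{P:gr}, so is the sequence of the $\gr\Psi$. Hence $\Psi$ is exact. The same results show that $\Psi(M)\neq0$ for $M\ne0$. Note also that $\Psi$ commutes with direct sums.

\emph{Step 2: every submodule $E\subseteq\Psi(M)$ equals $\Psi(M')$ for a submodule $M'\subseteq M$.} By Step 1 there is a largest $M'$ with $\Psi(M')\subseteq E$. Passing to $M/M'$, it is enough to show that if $E\neq0$ then $E$ contains $\Psi(M')$ for some $M'\ne0$.

Use the filtration of Lemma~\ref{L:canonical}, and let $e\in E$ be non-zero of least degree. It is killed by the negative $w_{i,n}$, so its class in $\overline M$ is killed by all negative generators of $\gr U$. By Lemma~\ref{L:canonical} this class is a vector $v\in M_{\le0}$. Consider the filtered map $X_0\to M$ sending $1$ to $v$. The $\sQ$-module $\overline{X_0}$ is generated by the class of $1$, so $\Psi(X_0)$ is generated over $\W$ by a lift of this class. The image of the lift in $\Psi(M)$ has the same class as $e$, and it equals $e$ because $\Psi(M)_{<0}=0$. Thus $\Psi(Uv)\subseteq E$.

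\emph{Step 3: $\Psi$ is full.} By Step 2, the graph of a homomorphism $\Psi(M_1)\to\Psi(M_2)$ is $\Psi(M')$ for some $M'\subseteq M_1\oplus M_2$. By Step 1 the projection $M'\to M_1$ is an isomorphism. So $M'$ is the graph of a homomorphism, which induces the given one.

\emph{Step 4: $\Psi$ is essentially surjective.} Its essential image is closed under direct sums, submodules and quotients. So it suffices to treat a module $E$ generated by one vector $v$. Choose $s$ as in Lemma~\ref{L:span}. By \eqref{e:grX}, $\gr X_s$ surjects onto $\sF\otimes\sQ/\sQ\sQ_{<-s}$, and so $\overline{X_s}$ surjects onto $\sQ/\sQ\sQ_{<-s}$. Choose $v'\in\Psi(X_s)_{\le0}$ whose class maps to $1$. The monomials in the $q_{i,n}$ corresponding to $\mathcal B_s$ form a basis of $\sQ/\sQ\sQ_{<-s}$, so the vectors $bv'$ with $b\in\mathcal B_s$ are linearly independent. Products of degree less than $-s$ kill $v'$, because $\Psi(X_s)_{<-s}=0$.

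By Lemma~\ref{L:span}, the submodule of $\Psi(X_s)\oplus E$ generated by $(v',v)$ is spanned by the vectors $(bv',bv)$ with $b\in\mathcal B_s$. It therefore embeds in $\Psi(X_s)$, and it surjects onto $E$. Hence $E$ is a subquotient of $\Psi(X_s)$ and lies in the essential image. \qed

\section{Duality and the two centres}\label{S:duality}

\subsection{Integral forms and the Miura map}\label{ss:miura}
Put $\kappa=k+h^\vee$, and let $\pi\subseteq C_-^0$ be the Heisenberg vertex algebra generated by the $\hat x(z)$ with $x\in\h$. It is the subspace of $C_-$ of $T$-weight zero, and as a vector space it is the polynomial ring $\k[J_\infty\h]$. The \emph{Miura map} is the homomorphism $\mu:C_-^0\to\pi$ induced by $\bb_-\to\h$. The \emph{top part} of an element of $\pi$ is its component of highest polynomial degree. Let $\mathcal P\subseteq\k[J_\infty\h]$ be the subalgebra generated by the $T^{(n)}(P_i|_\h)$.

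\begin{lemma}\label{L:miura}
The $T^{(n)}(P_i|_\h)$ are algebraically independent, and the $p$th powers lying in $\mathcal P$ are the elements of $\mathcal P^p$. The map $\mu$ is injective on $\W$, and top parts of elements of $\mu(\W)$ lie in $\mathcal P$. Moreover $\mu$ embeds $\W_R$ as a direct summand of $\pi_R$.
\end{lemma}
\begin{proof}
The Jacobian matrix of the $T^{(n)}(P_i|_\h)$ is block triangular, as in \cite[\S4]{ATV}. Its diagonal blocks are the Jacobian matrix of the separable map $\h\to\h/W$. So these functions have linearly independent differentials, which proves the first sentence.

Modulo the modes with index less than $-1$, the complex $C_{-,R}$ becomes the Chevalley--Eilenberg complex of $\n$ with coefficients in $R[f+\bb]$. As $R$ has characteristic zero, the image of $w_i$ is an $N$-invariant function on $f+\bb$. It has weight $d_i$ and linear term $q_i$. By Section~\ref{ss:slice}, these images are the restrictions of a system of basic invariants $P'_i$. The top part of $\mu(w_i)$ is the function $x\mapsto P'_i(f+x)=P'_i(x)$ on $\h$. So the images of the basis monomials of $\W$ have top parts forming a basis of $\mathcal P$.

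This argument applies over every residue field of $R$. A map of finite free $R$-modules which is injective over every residue field is split injective.
\end{proof}

We identify $\check\h$ with $\h^*$, and let $\nu:\h^*\to\h$ be given by $(\cdot|\cdot)$. If $r^\vee\kappa\check\kappa=1$, the map $-\kappa^{-1}\nu$ on generators defines an isomorphism $\iota:\check\pi\to\pi$. Exchanging $\g$ and $\check\g$ replaces $\iota$ by its inverse. Feigin and Frenkel proved the following over $\C$; see \cite{FF1,FF2}, \cite[Chapters~15--16]{FB} and \cite[Chapter~8]{Fr}.
\begin{enumerate}
\item[(F1)] For generic $k$, the map $\iota$ identifies the Miura images of $\W^{\check k}(\check\g)$ and $\W^k(\g)$.
\item[(F2)] For $\kappa=0$, view $\pi$ as the ring of functions of $\phi\in\check\h[[t]]$. Then $\mu(\W)$ is the pullback of the ring of functions on $\check G$-opers on the disc along $\phi\mapsto\partial_t+\check f-\phi$. Moreover $V^{G[[t]]}$ has Hilbert series $H(\tau)$.
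\end{enumerate}

Over $\C$, statement (F1) was extended to special levels by specialisation in \cite{AFO}. The same idea applies here.

\begin{proposition}\label{P:FF}
For every non-critical $k\in\k$, the map $\iota$ induces an isomorphism from $\check\W=\W^{\check k}(\check\g)$ to $\W=\W^k(\g)$.
\end{proposition}
\begin{proof}
As $r^\vee$ is invertible, inverting $\sk+h^\vee$ in $R$ gives the same ring as the analogous localisation for $\check\g$, and $\iota$ is defined over this ring. By Lemma~\ref{L:miura} the two Miura images are direct summands of the Heisenberg vertex algebra. They agree over the fraction field by (F1), so they are equal. Now specialise to $\k$.
\end{proof}

\subsection{The Miura images of the centres}
\begin{lemma}\label{L:muzeta}
The element $\mu(\zeta_i)$ is obtained from the restriction of $v_i$ to $f+\h[[t]]$ by the $p$-semilinear substitution $x_n\mapsto\hat x_n^p-\hat x_{pn}$, for $x\in\h(\Fp)$.
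\end{lemma}
\begin{proof}
By Lemma~\ref{L:ghost}, for $x$ in our basis of $\g$ the operator $\tilde x_n^p-(x^{[p]})_{pn}$ on $C$ equals $\hat x_n^p-\widehat{x^{[p]}}_{pn}$. These operators commute with one another. Let $n<0$. For $x\in\n$ the operator maps $C$ into $\cc C$. For $x\in\bb_-$ it preserves $C_-^0$, and for $x\in\n_-$ it maps $C^0_-$ into $\ker\mu$.
\end{proof}

The group $T[[t]]$ acts on $\Lambda$, fixing the vacuum and multiplying $\varphi_\alpha(z)$ and $\varphi^\alpha(z)$ by $\alpha(g(z))$ and its inverse. So it acts on $C$. It preserves $\pi$, where it acts by
\begin{equation}\label{e:shift}
\hat x(z)\mapsto\hat x(z)+\kappa\,(x\,|\,g(z)^{-1}\partial_zg(z)).
\end{equation}
Here $V$ contributes $k$ to the coefficient and $\Lambda$ contributes $h^\vee$. Note that $V^{G[[t]]}\subseteq\N$, and that on this subspace our weight is the usual conformal weight.

\begin{lemma}\label{L:HC}
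The map $\pr:V^{G[[t]]}\to\W$ is injective, and $\mu\pr(V^{G[[t]]})\subseteq\pi^{T[[t]]}$.
\end{lemma}
\begin{proof}
Define $d_0$, $\cc_0$ and $\pr_0$ as in Section~\ref{ss:brst}, with $\psi$ replaced by $0$. Facts (a)--(c) still hold, so $\cc_0C$ is acyclic for $d_0$. The differential $d_0$ commutes with $T[[t]]$.

Let $a\in V^{G[[t]]}$, and write $a=\sum uc_u$ with $u$ running over PBW monomials in $\cc_0$ and $c_u\in C_-$. Since $a$ has $T$-weight zero, $c_1\in\pi$ and the other $c_u$ have non-zero $T$-weights. As $\pr(uc_u)$ is a multiple of $c_u$, we get $\mu\pr a=c_1=\pr_0a$. Now $a$ is a $d_0$-cocycle, so $a-c_1=d_0b$ for some $b$. For $g\in T[[t]]$ this gives $a-gc_1=d_0(gb)$. Applying $\pr_0$ yields $c_1=gc_1$.

For injectivity, filter $C$ by the number of factors $x_n$ and $\varphi_{\alpha,n}$. On the associated graded algebra, $\pr_0$ is the quotient by the $e_{\alpha,n}$ and $\varphi_{\alpha,n}$. So if $a\neq0$ has PBW degree $j$, the component of $c_1$ of degree $j$ is the restriction to $J_\infty\h$ of the leading PBW term of $a$. This is non-zero by Theorem~\ref{T:known}(1) and Lemma~\ref{L:miura}.
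\end{proof}

\begin{proposition}\label{P:exchange}
Let $\kappa\ne0$ and identify $\check\W$ with $\W$ by Proposition~\ref{P:FF}. Then $\pr$ is an isomorphism from $V^k(\g)^{G[[t]]}$ onto $\z_p\check\W$.
\end{proposition}
\begin{proof}
The logarithmic derivatives of the units of $\k[[t]]$ are the series $\sum_{n\geq1}c_nt^{n-1}$ with $c_{pn}=c_n^p$. Let $x$ run over a basis of $\h(\Fp)$. Then $\pi$ is the polynomial ring in the $\hat x_{-n}$ with $p\nmid n$ and the elements
\[
\eta(x,n)=\hat x_{-n}^p-\kappa^{p-1}\hat x_{-pn}\qquad(n\ge1).
\]
By \eqref{e:shift}, $T[[t]]$ fixes the $\eta(x,n)$ and translates the other generators arbitrarily. So $\pi^{T[[t]]}$ is generated by the $\eta(x,n)$, and top parts of its elements are $p$th powers. By Lemma~\ref{L:miura}, the Hilbert series of
\[
\mathcal Z=\{w\in\W\mid\mu(w)\in\pi^{T[[t]]}\}
\]
is bounded coefficientwise by that of $\mathcal P^p$, which is $H(\tau^p)$.

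For $\beta\in\check\h(\Fp)$ we have
\[
\iota(\hat\beta_{-n}^p-\hat\beta_{-pn})=-\kappa^{-p}\eta(\nu\beta,n).
\]
So $\z_p\check\W\subseteq\mathcal Z$, by Lemma~\ref{L:muzeta} for $\check\g$. By Lemma~\ref{L:HC}, $\pr$ embeds $V^{G[[t]]}$ in $\mathcal Z$. Both subalgebras have Hilbert series $H(\tau^p)$, by Section~\ref{ss:pcentre} and Theorem~\ref{T:known}(2). Hence both equal $\mathcal Z$.
\end{proof}

\subsection{Completing the proof: non-critical levels}\label{ss:noncrit}
Let $Z_i\in V^{G[[t]]}$ be the element with $\pr Z_i=\check\zeta_i$. By Proposition~\ref{P:exchange}, the Harish-Chandra characters are exactly the homomorphisms
\[
Z_i\mapsto(\sigma(z)|\check q_i)^p,\qquad\sigma\in\Op_{\check G}.
\]
This is the indexing used in Theorem~\ref{T:duality}. For $\check\g$ we use the same indexing with the roles reversed.

Let $M\in\Cat^k(\g)_\chi$. The modes of $Z_i$ are endomorphisms of $M$, and $\Psi$ sends them to the modes of $\check\zeta_i$. Since $\Psi$ is faithful, $M$ has Harish-Chandra character $\sigma$ if and only if $\Psi(M)$ has $p$-character $\sigma$ as a $\check\W$-module. By Theorem~\ref{T:morita}(1), $\Cat^k(\g)_\chi^\sigma$ is therefore equivalent to the category of modules over $\W=\check\W$ on which
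\[
Y(\zeta_i,z)=(\chi(z)|q_i)^p\qquad\text{and}\qquad Y(\check\zeta_i,z)=(\sigma(z)|\check q_i)^p\qquad\text{for all }i.
\]
By symmetry, so is $\Cat^{\check k}(\check\g)_\sigma^\chi$. The twists \eqref{e:twist} preserve Harish-Chandra characters. Applying them for $G$ on one side of the equivalence, and for $\check G$ on the other, gives the last assertion of Theorem~\ref{T:duality}. \qed

\subsection{Completing the proof: the critical level}\label{ss:crit}
Let $\kappa=0$, so that $\lambda=0$. The pullback map in (F2) is defined over $\Z_{(p)}$, and it sends the coordinate $\check q_{i,-1}$ to a function with top part $\check P_i(-\phi(0))$. As in Lemma~\ref{L:miura}, it is split injective. Its image and the Miura image are thus direct summands over $\Z_{(p)}$ with the same complex span, so they coincide. Reducing to $\k$, we identify $\W$ with the ring of functions on $\check G$-opers on the disc. The characters of $\W$ are then the points $\sigma\in\Op_{\check G}$.

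Next, $\pr:V^{G[[t]]}\to\W$ is an isomorphism. It is injective by Lemma~\ref{L:HC}, and $\W$ has Hilbert series $H(\tau)$, so we need only know that $V^{G[[t]]}$ is at least this large. This is contained in \cite{ATV} and \cite[\S1.3]{DL}. It also follows from (F2): the characteristic zero invariants meet the $\Z_{(p)}$-form of $V$ in a direct summand, whose reduction consists of invariants. We use this isomorphism to index Harish-Chandra characters by $\Op_{\check G}$.

Since $\lambda=0$, the restriction of $v_i$ to $f+\bb[[t]]$ is $A\mapsto P_i(A(0))$. For $x\in\h(\Fp)$, the function $\hat x_{-1}^p-\hat x_{-p}$ of $\phi$ is the value of $\langle x,\phi^{[p]}+\partial_t^{p-1}\phi\rangle$ at $t=0$. As $P_i$ is defined over $\Fp$, Lemma~\ref{L:muzeta} gives
\[
\mu(\zeta_i)=P_i(\phi^{[p]}+\partial_t^{p-1}\phi)\big|_{t=0}.
\]
The $p$-curvature of $\partial_t+\check f-\phi$ lies in $\check\bb_-[[t]]$ and has diagonal part $-(\phi^{[p]}+\partial_t^{p-1}\phi)$. Its invariants are unchanged by gauge transformations. Hence $\zeta_i$ is the differential polynomial $P_i(-\curv(\sigma))$ in the coordinates of the oper $\sigma$.

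Now let $\chi$ be regular. By Lemma~\ref{L:regular} and \eqref{e:twist} we may assume that $\chi\in\Op_G$, so that $(\chi|q_i)=P_i(\chi)$. As in Section~\ref{ss:noncrit}, $\Psi$ identifies $\Cat^{-h^\vee}(\g)_\chi^\sigma$ with the category of $\W$-modules which satisfy \eqref{e:Wpchar} and on which all of $\W$ acts through the character $\sigma$. For a non-zero module of the latter kind, \eqref{e:Wpchar} is precisely \eqref{e:match}. So this is the category of vector spaces if \eqref{e:match} holds, and it is zero otherwise. This proves Theorem~\ref{T:critical}. \qed

\end{document}
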